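# The Schwarzian limit of Liouville quantum gravity via the mating of trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackiw–Teitelboim gravity on the disk reduces to the Schwarzian field theory, which is a measure on diffeomorphisms of the circle. Physicists have predicted that this theory is a limit of Liouville quantum gravity in which the coupling constant $\gamma$ tends to $0$ while the boundary becomes long. We prove this prediction for the measures themselves. The parametrization of the boundary of a quantum disk by quantum length converges to the Schwarzian measure of Bauerschmidt, Losev and Wildemann, at every temperature and together with the partition function. The proof uses no expansion of the Liouville action. It reads the conformal structure of the boundary off the crossings of an independent space-filling SLE, whose law is computed from the mating-of-trees theory.

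## 1 Introduction

Liouville quantum gravity (LQG) is a family of random surfaces indexed by $\gamma\in(0,2)$. In the disk topology it is described both by boundary Liouville conformal field theory (LCFT) [HRV] and by the mating-of-trees theory [DMS, AG]. Ang, Remy and Sun [ARS] combined the two descriptions to prove the formula of Fateev, Zamolodchikov and Zamolodchikov [FZZ], which gives the joint law of area and boundary length. They also found the variance of the mating-of-trees Brownian motion.

Jackiw–Teitelboim (JT) gravity is a second theory of two-dimensional quantum gravity. Its surfaces have constant negative curvature and a long fluctuating boundary. On the disk its only degree of freedom is the parametrization of the boundary, which is governed by the Schwarzian action [MSY]. The Schwarzian partition function was computed by Stanford and Witten [StW]. The measure was constructed rigorously by Bauerschmidt, Losev and Wildemann [BLW], following a proposal of Belokurov and Shavgulidze [BS].

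Saad, Shenker and Stanford [SSS] and Mertens and Turiaci [MT] argued that JT gravity is a $\gamma\to0$ limit of LQG. The evidence is that the FZZ formula and other exact amplitudes degenerate to Schwarzian amplitudes. Since both theories are now defined as measures, one can ask whether the first measure converges to the second. We prove that it does. To our knowledge this is the first rigorous derivation of the Schwarzian measure from a two-dimensional path integral.

We state the result in Section 1.1, outline the proof in Section 1.2, and discuss related work in Section 1.3.

### 1.1 The quantum disk and the Schwarzian measure

Throughout, $\theta=\pi\gamma^2/4$ and $\mathbb T=\mathbb R/\mathbb Z$. For a finite measure $m$ we write $m[F]=\int F\,dm$ and $m^\#=m/|m|$.

Let $\mathrm{QD}_{0,1}(\ell)$ be the finite measure describing the $\gamma$-quantum disk with boundary length $\ell$ and one quantum typical boundary point, the *root* [ARS, Section 2.3]. Let $A$ be its quantum area. The Liouville path integral with cosmological constant $\mu>0$ and fixed boundary length is the measure $e^{-\mu A}\mathrm{QD}_{0,1}(\ell)$.

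Embed the surface as $(\mathbb D,\phi,1)$. For $t\in[0,1]$, let $e^{2\pi i\varphi(t)}$ be the boundary point at counterclockwise quantum distance $t\ell$ from the root. A change of embedding composes $\varphi$ with a Möbius map. We remove this freedom by regarding $\varphi$ as an element of
$$\mathcal H=\{\text{increasing homeomorphisms of }[0,1]\text{ fixing }\tfrac13\text{ and }\tfrac23\}\cong \mathrm{Homeo}_+(\mathbb T)/\mathrm{PSL}_2(\mathbb R),$$
with the uniform topology.

For $\sigma>0$, the Schwarzian measure is formally
$$\exp\Big(\frac1{\sigma^2}\int_0^1\big(\mathrm{Sch}(\varphi)+2\pi^2\varphi'^2\big)\,dt\Big)\prod_t\frac{d\varphi(t)}{\varphi'(t)}\quad\text{modulo }\mathrm{PSL}_2(\mathbb R).$$
The definition in [BLW] is as follows. Sample $\xi$ from the Brownian bridge measure on $[0,1]$ from $0$ to $0$, with variance $\sigma^2$ per unit time and total mass $(2\pi\sigma^2)^{-1/2}$. Let $x_0$ be uniform on $\mathbb T$, and set
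$$\varphi(t)=x_0+\frac{\int_0^te^{\xi}}{\int_0^1e^\xi}.$$
Let $\widetilde{\mathcal M}_{\sigma^2}$ be the law of $\varphi$ weighted by $\exp(2\pi^2\sigma^{-2}\int_0^1\varphi'^2)$. By [BLW], this measure is invariant under post-composition with Möbius maps. Its quotient $\mathcal M_{\sigma^2}$ by a fixed, suitably normalized Haar measure has total mass
$$|\mathcal M_{\sigma^2}|=(2\pi/\sigma^2)^{3/2}e^{2\pi^2/\sigma^2}.\tag{1.1}$$
We view $\mathcal M_{\sigma^2}$ as a measure on $\mathcal H$.

**Theorem 1.1.** *Fix $\mu>0$ and set $M=\sqrt{\mu/\sin\theta}$. There are constants $C_\gamma=C_\gamma(\mu)$ with the following property. For every $\sigma>0$ and every bounded continuous $F:\mathcal H\to\mathbb R$,*
$$\lim_{\gamma\to0}C_\gamma\,\mathrm{QD}_{0,1}(\ell)\big[e^{-\mu A+M\ell}F(\varphi)\big]=\mathcal M_{\sigma^2}[F],\qquad\text{where }\ \ell=\frac{4\sigma^2}{\pi^2\gamma^4M}.$$

The factor $e^{M\ell}$ corresponds to the negative boundary cosmological constant $\mu_B=-M$, and plays the role of the boundary counterterm of JT gravity. For each $\gamma>0$ the homeomorphism $\varphi$ is singular, while the limit is a $C^1$ diffeomorphism.

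### 1.2 A proof strategy based on crossings of a space-filling SLE

The weight $e^{-\mu A}$ matters only through the ratio $\ell^2/A$ that it selects. We deduce Theorem 1.1 from the following statement.

**Theorem 1.2.** *Let $\sigma>0$. For each $\gamma$, let $\mathbb P_\gamma$ be a probability measure obtained by reweighting $\mathrm{QD}_{0,1}(\ell)^\#$ by a function of $A$, where $\ell$ and the function may depend on $\gamma$. Suppose that*
$$\frac{\pi\gamma^2\ell^2}{2A}\to\sigma^2\quad\text{in }\mathbb P_\gamma\text{-probability as }\gamma\to0.\tag{1.2}$$
*Then the $\mathbb P_\gamma$-law of $\varphi$ converges weakly to $\mathcal M^\#_{\sigma^2}$.*

**Corollary 1.3.** *Let $a>0$. For the quantum disk with unit boundary length conditioned on $A\le a\gamma^2$, the law of $\varphi$ converges to $\mathcal M^\#_{\sigma^2}$ with $\sigma^2=\pi/(2a)$.*

The limit is not Gaussian, and the conditioning has probability $\exp(-c\gamma^{-4}(1+o(1)))$. It is therefore difficult to estimate the field directly. Instead we run an independent space-filling $\mathrm{SLE}_{\kappa'}$ loop from the root, with $\kappa'=16/\gamma^2$. For small $\gamma$ this curve sweeps back and forth along the boundary. We record the boundary points at which it turns back and returns to within quantum distance $\varepsilon$ of the root, each time closer than before. The law of these points can be computed in two ways.

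- *Given the field*, the tip of the curve moves like a Brownian motion in a conformal coordinate that puts the root at infinity. The probability of $k$ returns from a given arc is approximately $\Delta^k/(k!)^2$, where $\Delta$ is the suitably normalized conformal length of the arc.
- *Averaged over the field*, the same event is an event for the mating-of-trees Brownian motion. This description is exact under $\mathbb P_\gamma$, because the area is the duration of that Brownian motion.

Equating the two answers gives all the joint moments of the conformal lengths of boundary arcs. They are expressed through an operator $\mathsf K$, which describes Brownian motion crossing a shrinking interval. The link with the Schwarzian measure is that the Hartman–Watson density is an eigenfunction of $\mathsf K$ (Lemma 3.3).

### 1.3 Related work and outlook

Semiclassical limits of LCFT were established in [LRV] and, with boundary, in [Cer]. There the limit is a solution of the classical Liouville equation with Gaussian fluctuations. In our regime the boundary length, in units of the curvature radius, grows like $\gamma^{-2}$, and an interacting theory survives. Sun, Wu and Xu [SWX] obtained genus zero Weil–Petersson volumes as a $\gamma\to0$ limit of polynomials arising from LQG. Mertens, Turiaci and Verlinde [MTV] derived Schwarzian correlation functions from LCFT formulas, and Losev [Los] proved these Schwarzian formulas for the measure of [BLW].

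Two ideas in our proof come from earlier work. The reduction of the Schwarzian theory to Liouville quantum mechanics in Section 3.1 is due to Bagrets, Altland and Kamenev [BAK]; we include a derivation in the form that we need. Recovering a random environment from the annealed law of a walk is the principle behind mixing measures for reinforced processes. In particular, our limiting picture was guided by the work of Lupu, Sabot and Tarrès [LST] on the Bass–Burdzy flow, although we use none of their results.

Our theorems concern the boundary parametrization and the partition function of the disk. We do not prove convergence of the bulk geometry to a region of the hyperbolic plane. We also leave open the disks with a heavy bulk insertion, which should converge to Schwarzian measures with a conical defect, and surfaces of other topologies.

**Organization of the paper.** Section 2 collects the background. Section 3 computes moments of the Schwarzian measure. Section 4 finds the same moments in the mating-of-trees Brownian motion. Section 5 treats the conformal side and completes the proofs.

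## 2 Preliminaries

### 2.1 Notation

We assume $\gamma<\sqrt2$, so that $\kappa'=16/\gamma^2>8$. We set
$$\lambda=\sigma^2/4,\qquad \mathcal Z(w)=\pi w^{-3/2}e^{\pi^2/(2w)},\qquad S_tF(w)=F(w+t).$$
We rescale quantum lengths so that the boundary of the disk has length $\lambda$. For $u\in[0,\lambda]$, the boundary point at counterclockwise rescaled distance $u$ from the root is $\mathbf x(u)$.

### 2.2 The mating-of-trees description of the quantum disk

Let $\eta$ be a counterclockwise space-filling $\mathrm{SLE}_{\kappa'}$ loop from the root. It is the limit of chordal $\mathrm{SLE}_{\kappa'}$ as the target approaches the starting point from the left. We use the following standard properties; see [MS, AG] and, for the change of target in (ii), [SW].

(i) The curve visits the boundary points in counterclockwise order. Given $\eta$ up to a stopping time $T>0$, the rest is a chordal $\mathrm{SLE}_{\kappa'}$ from $\eta(T)$ to the root in the unexplored domain.

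(ii) In $\mathbb H$ with the root at $0$, and until it hits $\infty$, the curve is an $\mathrm{SLE}_{\kappa'}(\kappa'-6)$ with force point $0^-$.

Sample $\eta$ independently of $\phi$ and parametrize it by quantum area. Let $L_t$ and $R_t$ be the quantum lengths of the left and right boundary arcs of the unexplored domain between $\eta(t)$ and the root, so that $(L_0,R_0)=(0,\ell)$. For $T<t$, the part of the left arc at time $T$ that is unvisited at time $t$ is a subarc adjacent to the root, of length $\min_{[T,t]}L$. The same holds on the right.

**Theorem 2.1** ([DMS], [AG, Theorem 1.1], [ARS, Theorem 1.3]). *Under $\mathrm{QD}_{0,1}(\ell)^\#$, the process $(L,R)$ is a Brownian motion with*
$$\operatorname{Var}L_t=\operatorname{Var}R_t=\mathbb a^2t,\qquad\operatorname{Cov}(L_t,R_t)=-\mathbb a^2t\cos\theta,\qquad \mathbb a^2=\frac2{\sin\theta},$$
*started from $(0,\ell)$ and conditioned to stay in the positive quadrant until it reaches the origin. Its duration is $A$.*

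We also use two consequences of [ARS, Theorem 1.2 and Lemma 3.2]. First, $|\mathrm{QD}_{0,1}(\ell)|$ is proportional to $\ell^{-1-\pi/\theta}$. Second, the law of $A$ is inverse gamma with shape $\pi/\theta$ and scale $\ell^2/(4\sin\theta)$.

### 2.3 Exponential functionals of Brownian motion

The Hartman–Watson density $\Theta_t(\rho)>0$ is defined for $t,\rho>0$ by
$$\int_0^\infty e^{-\alpha^2t/2}\,\Theta_t(\rho)\,dt=I_\alpha(\rho),\qquad\alpha\ge0,\tag{2.1}$$
where $I_\alpha$ is the modified Bessel function; see [MY].

**Lemma 2.2.** *Let $B$ be a standard Brownian motion started from $\log y$, and let $\omega\ge0$. Weight its law by $\exp(\frac{\omega^2}2\int_0^te^{4B})$. Write $y'=e^{B_t}$ and $D=\int_0^te^{2B}$. On $\{\omega D<\pi\}$, the pair $(B_t,D)$ has density*
$$k^\omega_t(y,y',D)=\frac{\omega}{\sin\omega D}\exp\Big(-\frac\omega2\cot(\omega D)\,(y^2+y'^2)\Big)\,\Theta_t\Big(\frac{\omega yy'}{\sin\omega D}\Big).$$

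*Proof.* For $\omega=0$, with the obvious interpretation, this is Yor's formula [MY]. By Lamperti's theorem, $e^B$ in the clock $D$ is a two-dimensional Bessel process $Y$. Moreover $t=\int Y^{-2}$ and $\int e^{4B}=\int Y^2$.

Hence the Laplace transform in $t$ of the density, at $\alpha^2/2$, is a Feynman–Kac kernel of the Bessel process of index $\alpha$ with a quadratic potential. For imaginary $\omega$, the Bessel bridge formula [RY, Chapter XI, Corollary 3.3] identifies this kernel as the stated expression with $I_\alpha$ in place of $\Theta_t$.

As a function of $\omega^2$, the kernel is the Laplace transform of a positive measure. It therefore converges, and the formula persists, up to the first real singularity $\omega^2=\pi^2/D^2$. Now invert using (2.1). ∎

### 2.4 Crossing sequences

Let $a,b$ be continuous nondecreasing functions of time, and let $a_0$ exceed the initial value of $a$. For $j\ge1$ define
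$$\tau_j=\inf\{t:a(t)>a_{j-1}\},\quad b_j=b(\tau_j),\quad\tau_j'=\inf\{t:b(t)>b_j\},\quad a_j=a(\tau_j').$$
We call $(b_j)_{j\ge1}$ the *crossing sequence* of $(a,b)$ at level $a_0$. It is invariant under time changes. It transforms in the obvious way if increasing homeomorphisms are applied to $a$ and to $b$.

**Lemma 2.3.** *Let $(a^n,b^n)\to(a,b)$ locally uniformly. Assume the following.*

1. *The times $\tau_j,\tau_j'$ of $(a,b)$ are finite, and $a$ takes the value $a_0$ only once.*
2. *The supports of $da$ and $db$ have no common point in $[\tau_1,\infty)$.*
3. *On each compact interval disjoint from the support of $da$, the function $a^n$ is constant for large $n$. The same holds for $b$.*

*Then each term of the crossing sequence of $(a^n,b^n)$ converges to the corresponding term for $(a,b)$.*

*Proof.* By the first assumption $\tau_1^n\to\tau_1$. The time $\tau_1$ is in the support of $da$. So it lies in an open interval on which $b$ is constant, with right endpoint $\tau_1'$.

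For small $\delta$ and large $n$, the function $b^n$ is constant on $[\tau_1-\delta,\tau_1'-\delta]$, while $b(\tau_1'+\delta)>b(\tau_1)$. Thus $\tau_1'^{\,n}\to\tau_1'$. Since $\tau_1'$ is in the support of $db$, we may exchange the roles of $a$ and $b$ and continue. ∎

## 3 The Schwarzian measure seen from a boundary point

In this section we express the moments of the Schwarzian measure in terms of hitting times of a three-dimensional Bessel process.

### 3.1 Reduction to Liouville quantum mechanics

For a $C^1$ diffeomorphism $\varphi$ and $u\in[0,\lambda]$, put $x_u=\varphi(u/\lambda)$ and $y_u=(dx_u/du)^{1/2}$. For $0<u<\lambda$ define
$$\rho_u=\frac{\pi y_0y_u}{\sin\pi(x_u-x_0)},\qquad X_u=-\pi y_0^2\cot\pi(x_u-x_0).$$
Thus $X$ is a projective coordinate in which the root is at infinity, and $dX_u/du=\rho_u^2$. The function $\rho$ is Möbius invariant.

Write $\langle F,G\rangle=\int_0^\infty FG\,d\rho/\rho$. For a standard Brownian motion $B$ started from $\log\rho$, set
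$$\mathsf T_tF(\rho)=\mathbb E\big[e^{-\frac12\int_0^te^{2B}}F(e^{B_t})\big].$$
This semigroup is symmetric for $\langle\cdot,\cdot\rangle$.

**Proposition 3.1.** *Let $0<u_1<\dots<u_k<\lambda$, and write $\rho_j=\rho_{u_j}$ and $X_j=X_{u_j}$. Under $\mathcal M_{\sigma^2}$, the variables $(\log\rho_j)_{j\le k}$ and $(X_{j+1}-X_j)_{j<k}$ have joint density*
$$c\,\Theta_{u_1}(\rho_1)\,e^{-\frac12(X_k-X_1)}\prod_{j=1}^{k-1}k^0_{u_{j+1}-u_j}(\rho_j,\rho_{j+1},X_{j+1}-X_j)\;\Theta_{\lambda-u_k}(\rho_k),\tag{3.1}$$
*where $c$ does not depend on $\lambda$, $k$ or the $u_j$.*

*Proof.* Put $B=\log y$. Since $\lambda=\sigma^2/4$, the process $B$ has unit variance under the bridge measure, and the weight becomes $\exp(\frac{\pi^2}2\int_0^\lambda e^{4B})$. Up to a numerical factor, $\widetilde{\mathcal M}_{\sigma^2}$ is therefore Lebesgue measure in $(x_0,B_0)$ times this weighted bridge measure, disintegrated at $\int_0^\lambda e^{2B}=1$.

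Write $x_j,y_j,B_j$ for the values at $u_j$, with $u_0=0$, $u_{k+1}=\lambda$, $x_{k+1}=x_0+1$ and $y_{k+1}=y_0$. Let $D_j=x_{j+1}-x_j\in(0,1)$. By Lemma 2.2, the law of $(x_j,B_j)_{j=0}^k$ is a constant multiple of
$$\prod_{j=0}^kk^\pi_{u_{j+1}-u_j}(y_j,y_{j+1},D_j)\,dx_j\,dB_j.\tag{3.2}$$
By rotation invariance we may compute with $x_0=0$. For $1\le j<k$, elementary trigonometry gives
$$X_{j+1}-X_j=\frac{\pi y_0^2\sin\pi D_j}{\sin\pi x_j\,\sin\pi x_{j+1}},\qquad\frac{\rho_j\rho_{j+1}}{X_{j+1}-X_j}=\frac{\pi y_jy_{j+1}}{\sin\pi D_j},$$
$$\frac{\rho_j^2+\rho_{j+1}^2}{X_{j+1}-X_j}=\pi\cot(\pi D_j)(y_j^2+y_{j+1}^2)+\pi y_j^2\cot\pi x_j-\pi y_{j+1}^2\cot\pi x_{j+1}.$$

The second identity matches the factors $\Theta$ in (3.1) and (3.2). Summing the third identity over $j$ gives
$$\sum_{j=0}^k\pi\cot(\pi D_j)(y_j^2+y_{j+1}^2)=X_k-X_1+\sum_{j=1}^{k-1}\frac{\rho_j^2+\rho_{j+1}^2}{X_{j+1}-X_j},$$
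which matches the exponential factors. Finally, the first identity and $dX_j=\pi^2y_0^2\,dx_j/\sin^2\pi x_j$ give
$$\prod_{j=0}^k\frac\pi{\sin\pi D_j}\prod_{j=1}^kdx_j=y_0^{-2}\,\frac{\prod_{j=1}^kdX_j}{\prod_{j=1}^{k-1}(X_{j+1}-X_j)}.$$

Thus (3.2) is a constant multiple of the product of the measure with density (3.1) and the measure
$$y_0^{-2}\,dx_0\,dB_0\,dX_1=\frac{\pi^2\,dx_0\,dx_1\,dB_0}{\sin^2\pi(x_1-x_0)}.$$
The group $\mathrm{PSL}_2(\mathbb R)$ acts simply transitively on the triples $(x_0,x_1,B_0)$ with $x_0\ne x_1$, and it preserves this measure. So this is a Haar measure, and taking the quotient removes it. ∎

**Corollary 3.2.** *There is a constant $c_0>0$ such that, for all $w,w',t>0$,*
$$\langle\Theta_w,\Theta_{w'}\rangle=c_0\mathcal Z(w+w'),\qquad\mathsf T_t\Theta_w=\Theta_{w+t}.\tag{3.3}$$
*For $0<u_1<\dots<u_k<\lambda$ we have*
$$\mathcal M_{\sigma^2}^\#\Big[\prod_{j=1}^k\rho_{u_j}^2\Big]=\frac{\langle\Theta_{u_1},\ \rho^2\,\mathsf T_{u_2-u_1}\rho^2\cdots\mathsf T_{u_k-u_{k-1}}\rho^2\,\Theta_{\lambda-u_k}\rangle}{c_0\mathcal Z(\lambda)}.\tag{3.4}$$
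*Moreover, $\mathcal M^\#_{\sigma^2}[e^{(X_q-X_p)/2}]<\infty$ whenever $0<p<q<\lambda$.*

*Proof.* The first identity in (3.3) follows from (3.1) with $k=1$ and (1.1). The second follows by comparing the law of $\rho_{u_2}$ given by (3.1) with $k=2$ to the law given by $k=1$. Integrating out the increments of $X$ in (3.1) gives (3.4).

For the last claim, the factor $e^{(X_q-X_p)/2}$ cancels the exponential in (3.1) with $k=2$. What remains is the ordinary heat semigroup in $\log\rho$, which is an $L^2$ contraction. It is paired with $\Theta_p$ and $\Theta_{\lambda-q}$, which are square integrable by (3.3). ∎

### 3.2 The crossing operator

For $z\in[0,1]$, let $\zeta_z$ be the time at which a three-dimensional Bessel process started from $z$ hits $1$. It is stochastically dominated by $\zeta_0$, and
$$\mathbb E[e^{-c^2\zeta_0/2}]=\frac c{\sinh c}\qquad\text{for }\operatorname{Re}c^2>-\pi^2.$$
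For a function $F$ on $(0,\infty)$ define
$$\mathsf KF(w)=\frac1w\,\mathbb E\Big[\sqrt{w'/w}\;F(w')\Big],\qquad\text{where }\ \frac1{w'}=\frac1w+\zeta_0.\tag{3.5}$$

**Lemma 3.3.** *For each $\rho>0$, the function $w\mapsto\Theta_w(\rho)$ is an eigenfunction of $\mathsf K$ with eigenvalue $\rho$.*

*Proof.* Let $\mathcal C$ be the polygonal contour through $\infty-i\pi$, $4-i\pi$, $4+i\pi$ and $\infty+i\pi$. On it we have $|\arg c|<\pi/4$. Schläfli's formula and the Laplace transform of the Brownian hitting density give
$$I_\alpha(\rho)=\frac1{2\pi i}\int_{\mathcal C}e^{\rho\cosh c-\alpha c}\,dc,\qquad e^{-\alpha c}=\int_0^\infty e^{-\alpha^2w/2}\,\frac{c\,e^{-c^2/(2w)}}{\sqrt{2\pi w^3}}\,dw.$$
By (2.1) and an integration by parts in $c$,
$$\Theta_w(\rho)=\frac1{2\pi i}\int_{\mathcal C}e^{\rho\cosh c}\,\frac{c\,e^{-c^2/(2w)}}{\sqrt{2\pi w^3}}\,dc=\frac\rho{2\pi i}\int_{\mathcal C}e^{\rho\cosh c}\,\frac{\sinh c\;e^{-c^2/(2w)}}{\sqrt{2\pi w}}\,dc.$$
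By (3.5), $\mathsf K$ maps $w^{-1/2}e^{-c^2/(2w)}\sinh c$ to $c\,w^{-3/2}e^{-c^2/(2w)}$. Applying $\mathsf K$ to the last expression therefore gives $\rho$ times the middle one. Fubini's theorem applies because $e^{\rho\cosh c}$ decays superexponentially along $\mathcal C$. ∎

**Proposition 3.4.** *For $0<u_1<\dots<u_k<\lambda$,*
$$\mathcal M_{\sigma^2}^\#\Big[\prod_{j=1}^k\rho_{u_j}^2\Big]=\frac{\big(\mathsf K^2S_{u_2-u_1}\mathsf K^2\cdots S_{u_k-u_{k-1}}\mathsf K^2S_{\lambda-u_k}\mathcal Z\big)(u_1)}{\mathcal Z(\lambda)}.$$

*Proof.* For $G\ge0$ let $F_G(w)=\langle\Theta_w,G\rangle$. Lemma 3.3, (3.3) and Tonelli's theorem give
$$\mathsf KF_G=F_{\rho G},\qquad S_tF_G=F_{\mathsf T_tG},\qquad c_0S_t\mathcal Z=F_{\Theta_t}.$$
Apply these identities from right to left and compare with (3.4). ∎

## 4 Crossings in quantum length

From now on we work under the assumptions of Theorem 1.2. We also write $\mathbb P_\gamma$ for the joint law of $(\phi,\eta)$. The reweighting depends only on $\phi$, so $\eta$ modulo parametrization is still independent of $\phi$. Let
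$$l=\lambda L/\ell,\qquad r=\lambda R/\ell$$
be the rescaled boundary length processes.

Fix $p\in(0,\lambda)$. Let $T$ be the time at which $\eta$ hits $\mathbf x(p)$, that is, the first time that $r=\lambda-p$. For $\varepsilon>0$ let $E_\varepsilon=\{l_T>2\varepsilon\}$. On this event, let $(U_j)_{j\ge1}$ be the crossing sequence at level $-\varepsilon$ of
$$a(t)=-\min_{[T,t]}l,\qquad b(t)=\lambda-\min_{[0,t]}r.\tag{4.1}$$
Thus $\mathbf x(U_1)$ is the last boundary point that $\eta$ has reached when it first returns to within distance $\varepsilon$ of the root along the left arc at time $T$. The later points $\mathbf x(U_j)$ correspond to successively closer returns.

The goal of this section is the following.

**Proposition 4.1.** *Let $q<\lambda$, and let $\mathcal U$ be a product of $k$ subintervals of $(p,q]$. Then*
$$\lim_{\varepsilon\to0}\lim_{\gamma\to0}\ \varepsilon^{-k}\,\mathbb P_\gamma\big[E_\varepsilon,\ (U_1,\dots,U_k)\in\mathcal U\big]=\frac1{k!}\int_{\mathcal U\cap\{u_1<\dots<u_k\}}\mathcal M^\#_{\sigma^2}\Big[\prod_{j=1}^k\rho_{u_j}^2\Big]\,du,$$
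*and the right side is finite. Moreover, $\lim_{\varepsilon\to0}\lim_{\gamma\to0}\mathbb P_\gamma[E_\varepsilon]=1$.*

### 4.1 The limit of the boundary length process

Let $(z_v)_{v\ge1/\lambda}$ be Brownian motion conditioned to stay in $(0,1)$, started from $0$. Its generator is $\frac12\partial_z^2+\pi\cot(\pi z)\,\partial_z$. Let $\mathbb Q$ be the law of
$$(l_v,r_v)=\Big(\frac{z_v}v,\ \frac{1-z_v}v\Big),\qquad v\ge1/\lambda.$$

**Lemma 4.2.** *After a time change, the $\mathbb P_\gamma$-law of $(l,r)$ converges to $\mathbb Q$ in the locally uniform topology.*

*Proof.* Write $L=\mathbb a\varrho\sin\psi$ and $R=\mathbb a\varrho\sin(\theta-\psi)$. By Theorem 2.1, before reweighting, $\varrho e^{i\psi}$ is a standard planar Brownian motion in the cone of angle $\theta$, conditioned to exit at the vertex. It starts from $\varrho_0=\ell/\sqrt{2\sin\theta}$. The conditioning is the Doob transform by $\varrho^{-\pi/\theta}\sin(\pi\psi/\theta)$.

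By the skew product decomposition, $\varrho$ is a Bessel process of index $-\pi/\theta$ stopped at $0$. Moreover $\psi=\theta z_v$, where $z$ is independent of $\varrho$ and
$$v=\frac1\lambda+\frac1{\theta^2}\int_0^t\frac{dt'}{\varrho_{t'}^2}.$$
The area $A$ is the lifetime of $\varrho$, so the reweighting affects only its law.

Given $A$, the process $\varrho$ is a Bessel bridge of dimension $2+2\pi/\theta$ from $\varrho_0$ to $0$ with duration $A$. By the time change representation of Bessel bridges [RY, Chapter XI],
$$\varrho_t=\frac{\tilde\varrho(Ax)}{1+x},\qquad x=\frac t{A-t},\qquad\frac{dt}{\varrho_t^2}=\frac{A\,dx}{\tilde\varrho(Ax)^2},$$
where $\tilde\varrho$ is a Bessel process of the same dimension started from $\varrho_0$.

Assumption (1.2) says that $A/\varrho_0^2=(1+o(1))\,\theta^2/\lambda$ in probability. The dimension is $O(1/\theta)$, so by scaling $\tilde\varrho(Ax)/\varrho_0\to1$ in probability, locally uniformly in $x$. Hence $v=(1+x)/\lambda+o(1)$ and $\varrho/\varrho_0=1/(\lambda v)+o(1)$. The claim now follows from
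$$l=\lambda\,\frac\varrho{\varrho_0}\,\frac{\sin\theta z_v}{\sin\theta},\qquad r=\lambda\,\frac\varrho{\varrho_0}\,\frac{\sin\theta(1-z_v)}{\sin\theta}.\qquad∎$$

### 4.2 Brownian motion in a shrinking interval

Under $\mathbb Q$ the total length $w=l+r=1/v$ is deterministic. We now use the time $s=\lambda-w$. Consider the *reference process*
$$l_s=l_0-B_s-s/2,\qquad r_s=r_0+B_s-s/2,$$
where $B$ is a standard Brownian motion. We weight each path by $e^{s/8}$, where $s$ is its duration. The generator is
$$\mathcal A=\tfrac12(\partial_l-\partial_r)^2-\tfrac12(\partial_l+\partial_r)+\tfrac18.$$
The weighted process is invariant under translations and under exchanging $l$ and $r$.

Let $\Omega(l,r)=w^{-1/2}e^{lr/(2w)}$. In the coordinates $z=l/w$ and $v=1/w$, direct differentiation gives the Appell transformation
$$\mathcal A(\Omega g)=\Omega\,w^{-2}\big(\tfrac12\partial_z^2+\partial_v\big)g.\tag{4.2}$$
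Taking $g=e^{\pi^2v/2}\sin\pi z$ shows that $\mathbb Q$ is the Doob transform of the weighted reference process, killed on leaving the quadrant, by
$$H(l,r)=\Omega(l,r)\,e^{\pi^2/(2w)}\sin(\pi l/w).$$
Note that $H(l,r)/l\to\mathcal Z(r)$ as $l\to0$, locally uniformly in $r>0$.

Start the weighted reference process from $(x,y)$ with $x,y>0$. Let $\mathsf P_yF(x)$ be the expectation of $F(l)$ at the first time that $r=0$, on the event that $l$ has stayed positive. By (4.2), the Doob transform by $\Omega$ makes $z$ a standard Brownian motion in the time $v$. This Brownian motion exits $(0,1)$ at $1$ with probability $z$, and on that event it is a three-dimensional Bessel process. Therefore, with $w=x+y$,
$$\mathsf P_yF(x)=\frac xw\,e^{xy/(2w)}\,\mathbb E\Big[\sqrt{w'/w}\;F(w')\Big],\qquad\frac1{w'}=\frac1w+\zeta_{x/w}.\tag{4.3}$$
We let $\mathsf P_0$ be the identity.

Suppose that $F$ is continuous and $|F(w)|\le Cw^{-n}$ on $(0,\lambda]$. Since $\zeta_0$ has all moments, (3.5) and (4.3) give
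$$|\mathsf P_yF(w)|\le C'w^{-n},\qquad|\mathsf KF(w)|\le C'w^{-n-1},\tag{4.4}$$
uniformly for $w,y\le\lambda$. Both functions are continuous, jointly in $w$, $y$ and any parameters on which $F$ depends continuously. The same two formulas show that
$$\mathsf KF(w)=\lim_{x\to0}x^{-1}\,\mathsf P_{w-x}F(x).\tag{4.5}$$
The strong Markov property gives $\mathsf P_y\mathsf P_{y'}=\mathsf P_{y+y'}$. Together with (4.5), this yields
$$\mathsf K\mathsf P_y=S_y\mathsf K.\tag{4.6}$$

**Lemma 4.3.** *Start the weighted reference process at distance $x$ above a given level of $l$, and stop it when $l$ hits that level. Let $y$ be the amount by which the running minimum of $r$ has then decreased, and let $w'$ be the height of $r$ above its running minimum. The weighted law of $(y,w')$ is*
$$dy\,(\mathsf P_y\mathsf K)(x,dw').$$
*The same holds with $l$ and $r$ exchanged.*

*Proof.* Index the excursions of $r$ above its running minimum by the decrease $y$ of that minimum. With this normalization, the Itô measure is the limit as $h\to0$ of $h^{-1}$ times the law of the process started at height $h$ and killed at height $0$.

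The kernel $\mathsf P_y$ describes the path up to the start of the excursion with index $y$, on the event that $l$ has not hit the level. By (4.5) and the symmetry between $l$ and $r$, the kernel $\mathsf K$ describes an excursion up to the time at which $l$ hits the level. The claim is the compensation formula. ∎

### 4.3 Proof of Proposition 4.1

*Step 1: the limit $\gamma\to0$.* Under $\mathbb Q$, the process $(l,r)$ at times in $(0,\lambda)$ is locally absolutely continuous with respect to the reference process. It follows that $T$ is almost surely a continuous functional of the path. We check the assumptions of Lemma 2.3 for the pair (4.1).

Both coordinates stay positive and tend to $0$, so all crossing times are finite. The level $-\varepsilon$ is almost surely attained only once. The supports of $da$ and $db$ are the sets on which $l$ and $r$ equal the respective running minima. This gives the third assumption for any uniformly approximating sequence of paths.

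At a common point $s>T$ of the two supports, we would have $|B_s-B_{s'}|\le(s-s')/2$ for all $s'\in[T,s]$. Brownian motion almost surely has no such one-sided Lipschitz point. This gives the second assumption.

By Lemmas 4.2 and 2.3, the variables $l_T$ and $U_j$ therefore converge jointly in law. Their limits have continuous distributions, as Step 2 shows. So it suffices to prove the proposition with $\mathbb Q$ in place of $\lim_{\gamma\to0}\mathbb P_\gamma$.

*Step 2: an exact formula.* If the conditioned process starts from $(x,\lambda-x)$ with $0<x<p$, then $l_T$ has law
$$\frac{\mathsf P_{p-x}(x,dw)\,H(w,\lambda-p)}{H(x,\lambda-x)}.$$
Letting $x\to0$ and using (4.5), we see that under $\mathbb Q$ it has law $\mathcal Z(\lambda)^{-1}\mathsf K(p,dw)H(w,\lambda-p)$. In particular $l_T>0$ almost surely, which proves the last assertion of the proposition.

Set $u_0=p$ and $\delta_0=\varepsilon$. Let $\delta_j$ be the running minimum of $l$ at the time $\tau_j'$, and let $u_j$ be the value of $U_j$. At the time $\tau_k$ we have $l=\delta_{k-1}$ and $r=\lambda-u_k+w'$, where $w'$ is the height of $r$ above its minimum.

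Apply Lemma 4.3 alternately to $r$ and to $l$, a total of $2k-1$ times, and then weight by $H$ at the time $\tau_k$. This gives
$$\mathbb Q\big[E_\varepsilon,\ (U_j)_{j\le k}\in\mathcal U\big]=\frac1{\mathcal Z(\lambda)}\int du\int d\delta\ \big(\mathsf K\,S^\varepsilon\,\mathsf G\,h\big)(p),\tag{4.7}$$
where
$$\mathsf G=(\mathsf P_{u_1-u_0}\mathsf K)(\mathsf P_{\delta_0-\delta_1}\mathsf K)(\mathsf P_{u_2-u_1}\mathsf K)\cdots(\mathsf P_{\delta_{k-2}-\delta_{k-1}}\mathsf K)(\mathsf P_{u_k-u_{k-1}}\mathsf K),$$
$$S^\varepsilon F(w)=1_{w>2\varepsilon}\,F(w-\varepsilon),\qquad h(w)=H(\delta_{k-1},\lambda-u_k+w).$$
The first integral is over the increasing sequences in $\mathcal U$. The second is over $\varepsilon>\delta_1>\dots>\delta_{k-1}>0$, and is absent when $k=1$.

*Step 3: the limit $\varepsilon\to0$.* Put $\delta_j=\varepsilon x_j$, so that $x_0=1$. Since $\lambda-u_k\ge\lambda-q>0$, the function $h/\varepsilon$ is uniformly bounded. It converges to $x_{k-1}S_{\lambda-u_k}\mathcal Z$.

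By (4.4), and because $w-\varepsilon\ge w/2$ when $w>2\varepsilon$, the integrand in (4.7) is $O(\varepsilon)$ uniformly. Dominated convergence therefore applies. Each $\mathsf P_{\delta_{j-1}-\delta_j}$ tends to the identity, and
$$\int_{1>x_1>\dots>x_{k-1}>0}x_{k-1}\,dx=\frac1{k!}.$$
Using (4.6), we conclude that $\varepsilon^{-k}$ times (4.7) converges to the finite limit
$$\frac1{k!\,\mathcal Z(\lambda)}\int du\ \big(\mathsf K^2S_{u_2-u_1}\mathsf K^2\cdots S_{u_k-u_{k-1}}\mathsf K^2S_{\lambda-u_k}\mathcal Z\big)(u_1).$$
Proposition 3.4 completes the proof. ∎

## 5 Crossings in conformal coordinates and proof of the main results

### 5.1 SLE with a large parameter

We normalize the Loewner equation as
$$\partial_tg_t=\frac{2/\kappa'}{g_t-W_t}.$$
For chordal $\mathrm{SLE}_{\kappa'}$, the driving function $W$ is then a standard Brownian motion $B$.

For the loop, property (ii) of Section 2.2 gives the following description. Let $O_t=g_t(0^-)$. Then $Z=W-O$ is a Bessel process of dimension $3-8/\kappa'$ started from $0$ and driven by $B$, and
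$$W_t=B_t+\frac{\kappa'-6}{\kappa'}\int_0^t\frac{ds}{Z_s},\qquad O_t=-\frac2{\kappa'}\int_0^t\frac{ds}{Z_s}=-\frac{2(Z_t-B_t)}{\kappa'-4}.$$
So $O\to0$ locally uniformly in probability as $\kappa'\to\infty$. In both cases $W-B$ is nondecreasing, and the laws of $W$ are tight.

**Lemma 5.1.** *In either case, let $T_x$ be the time at which $x>0$ is swallowed. As $\kappa'\to\infty$, the times $T_x$ are tight. Both $W_{T_x}$ and $\max_{[0,T_x]}W$ tend to $x$ in probability.*

*Proof.* Since $g_t(x)\ge x$, we have $W_{T_x}=g_{T_x}(x)\ge x$.

For $0<\delta<x$, let $\tau$ be the first time that $W=x-\delta$. These times are tight because $W\ge B$. We have $g_\tau(x)-x\le2\tau/(\kappa'\delta)\to0$, so $g_\tau(x)-W_\tau=\delta+o(1)$.

After time $\tau$, the process $g_t(x)-W_t$ is dominated by a Bessel process of dimension $1+4/\kappa'\le3/2$. By scaling, $T_x-\tau\le\delta$ with probability tending to $1$ as $\kappa'\to\infty$ and then $\delta\to0$. Tightness of the laws of $W$ now gives $\max_{[0,T_x]}W\le x+o(1)$. ∎

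**Lemma 5.2.** *Let $[-a(t),b(t)]$ be the intersection of the chordal $\mathrm{SLE}_{\kappa'}$ hull with $\mathbb R$. Let $(b_j)$ be the crossing sequence of $(a,b)$ at level $1$. As $\kappa'\to\infty$, the vector $(b_1,\dots,b_k)$ converges in law to a distribution with a density $f_k$ on $\{0<b_1<\dots<b_k\}$ satisfying*
$$\frac{(1+b_k)^{-2k}}{k!}\le f_k(b_1,\dots,b_k)\le\frac1{k!}.\tag{5.1}$$
*The probabilities of products of intervals converge uniformly over all such products.*

*Proof.* Use the same Brownian motion $W$ for all $\kappa'$. By Lemma 5.1 and symmetry, the swallowing time of each $x\neq0$ converges in probability to the hitting time of $x$ by $W$. So every sequence of values $\kappa'\to\infty$ has a subsequence along which $(a,b)\to(-\min W,\max W)$ locally uniformly, almost surely.

Consider a compact time interval on which $W$ stays strictly below its running maximum. For large $\kappa'$ we have $W<b$ on this interval. An unswallowed point $x>0$ satisfies $g_t(x)\ge x\ge b(t)$, so no positive point is swallowed there. This gives the third assumption of Lemma 2.3, and the other two are clear. Hence the crossing sequence converges to that of $(-\min W,\max W)$.

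For Brownian motion, the gambler's ruin formula gives the successive conditional laws
$$\mathbb P[b_j\in db\mid\text{past}]=\frac{a_{j-1}+b_{j-1}}{(a_{j-1}+b)^2}\,db,\qquad\mathbb P[a_j\in da\mid\text{past}]=\frac{a_{j-1}+b_j}{(a+b_j)^2}\,da,$$
for $b>b_{j-1}$ and $a>a_{j-1}$, where $a_0=1$ and $b_0=0$. Multiplying them gives
$$f_k=\int_{1<a_1<\dots<a_{k-1}}\frac1{(1+b_1)(a_{k-1}+b_k)}\prod_{j=1}^{k-1}\frac{da_j}{(a_j+b_j)(a_j+b_{j+1})}.$$
When all $b_j$ vanish, this integral equals $1/k!$. In general, each of the $2k$ factors in the denominator lies between its value at $b=0$ and $1+b_k$ times that value. This proves (5.1).

The convergence is uniform because distribution functions converge uniformly when the limit has continuous marginals. ∎

The next lemma says that running the loop until time $T$ does not distort the rest of the boundary. Set
$$\mathbf X(u)=-\cot\big(\pi\varphi(u/\lambda)\big),$$
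a projective coordinate on $\partial\mathbb D$ with the root at infinity. Let $G$ be a conformal map from the unexplored domain at time $T$ to $\mathbb H$, sending $\eta(T)=\mathbf x(p)$ to $0$ and the root to $\infty$.

**Lemma 5.3.** *For $p<u<q<\lambda$, as $\gamma\to0$,*
$$\frac{G(\mathbf x(u))}{G(\mathbf x(q))}-\frac{\mathbf X(u)-\mathbf X(p)}{\mathbf X(q)-\mathbf X(p)}\longrightarrow0\quad\text{in probability}.$$

*Proof.* Condition on $\phi$. Map the disk to $\mathbb H$ so that the root, $\mathbf x(p)$ and $\mathbf x(q)$ go to $0$, $1$ and $\infty$. The conditional law of the curve does not depend on $\phi$. If $\mathbf x(u)$ goes to $x>1$, the two ratios in the statement are
$$\frac{g_{T_1}(x)-W_{T_1}}{g_{T_1}(x)-O_{T_1}}\qquad\text{and}\qquad\frac{x-1}x.$$
By Lemma 5.1, $W_{T_1}\to1$ and $O_{T_1}\to0$ in probability. For fixed $x>1$, with probability tending to one,
$$0\le g_{T_1}(x)-x\le\frac{2T_1}{\kappa'\,(x-\max_{[0,T_1]}W)},$$
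and the right side tends to $0$.

Both ratios are increasing functions of $x$ with values in $[0,1]$, and the second is a homeomorphism from $(1,\infty)$ onto $(0,1)$. So the convergence is uniform in $x>1$. ∎

### 5.2 Proof of Theorem 1.2

Fix $0<p=u_0<u_1<\dots<u_m=q<\lambda$. On $E_\varepsilon$, consider the point of the left arc at time $T$ whose rescaled quantum distance from the root is $\varepsilon$. Normalize $G$ by sending this point to $-1$, and put
$$\Delta_i=G(\mathbf x(u_i))-G(\mathbf x(u_{i-1})),\qquad D=\Delta_1+\dots+\Delta_m.$$
We will show that $(\Delta_i/\varepsilon)_i$ converges to $(X_{u_i}-X_{u_{i-1}})_i$ under $\mathcal M^\#_{\sigma^2}$.

*Step 1: the conditional crossing probabilities.* Given $\phi$ and $\eta[0,T]$, the image under $G$ of the rest of the curve is a chordal $\mathrm{SLE}_{\kappa'}$. Quantum length parametrizes both boundary arcs homeomorphically. Hence the crossing sequence of this SLE at level $1$ is $(G(\mathbf x(U_j)))_j$.

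Let $\mathbf k=(k_1,\dots,k_m)$ be a multi-index with $k=\sum_ik_i\ge1$. Write $\mathbf k!=\prod_ik_i!$ and $\Delta^{\mathbf k}=\prod_i\Delta_i^{k_i}$, and let
$$\mathcal U_{\mathbf k}=(u_0,u_1]^{k_1}\times\dots\times(u_{m-1},u_m]^{k_m}.$$
By the uniform convergence in Lemma 5.2, as $\gamma\to0$ with $\varepsilon$ fixed,
$$\mathbb P_\gamma\big[E_\varepsilon,\ (U_j)_{j\le k}\in\mathcal U_{\mathbf k}\big]=\mathbb E_\gamma\big[1_{E_\varepsilon}\,\pi_{\mathbf k}(\Delta)\big]+o(1).\tag{5.2}$$
Here $\pi_{\mathbf k}(\Delta)\le1$ is the integral of $f_k$ over the corresponding product of intervals. By (5.1),
$$(1+D)^{-2k}\,\frac{\Delta^{\mathbf k}}{k!\,\mathbf k!}\le\pi_{\mathbf k}(\Delta)\le\frac{\Delta^{\mathbf k}}{k!\,\mathbf k!}.$$
Considering the cases $D\le1$ and $D>1$ separately, we obtain
$$\Big|\pi_{\mathbf k}(\Delta)-\frac{\Delta^{\mathbf k}}{k!\,\mathbf k!}\,1_{D\le1}\Big|\le C_k\,(D\wedge1)^{k+1}.\tag{5.3}$$

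*Step 2: an a priori bound.* By (5.1), the integral of $f_n$ over $\{b_n\le D\}$ is at least $4^{-n}(n!)^{-2}(D\wedge1)^n$. Apply (5.2) to the box $(p,q]^n$ and use Proposition 4.1. For every $n\ge1$ we get
$$\limsup_{\gamma\to0}\mathbb E_\gamma\big[1_{E_\varepsilon}(D\wedge1)^n\big]=O(\varepsilon^n)\qquad\text{as }\varepsilon\to0.\tag{5.4}$$
In particular, the event $E'_\varepsilon=E_\varepsilon\cap\{D\le1\}$ has probability tending to $1$ as $\gamma\to0$ and then $\varepsilon\to0$.

*Step 3: convergence of moments.* Since $dX_u/du=\rho_u^2$, the right side of Proposition 4.1 for $\mathcal U=\mathcal U_{\mathbf k}$ equals
$$\frac1{k!\,\mathbf k!}\,\mathcal M^\#_{\sigma^2}\Big[\prod_i(X_{u_i}-X_{u_{i-1}})^{k_i}\Big].$$
Combine this with (5.2), (5.3) and the case $n=k+1$ of (5.4). We find
$$\lim_{\varepsilon\to0}\limsup_{\gamma\to0}\ \Big|\,\mathbb E_\gamma\big[1_{E'_\varepsilon}\,\varepsilon^{-k}\Delta^{\mathbf k}\big]-\mathcal M^\#_{\sigma^2}\Big[\prod_i(X_{u_i}-X_{u_{i-1}})^{k_i}\Big]\Big|=0.$$

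Take any sequence $\gamma_n\to0$. By a diagonal argument, we may choose $\varepsilon_n\to0$ so slowly that all these moments converge and $\mathbb P_{\gamma_n}[E'_{\varepsilon_n}]\to1$. The limiting vector has an exponential moment by Corollary 3.2, so it is determined by its moments. Therefore
$$(\Delta_i/\varepsilon_n)_{i\le m}\longrightarrow(X_{u_i}-X_{u_{i-1}})_{i\le m}\quad\text{in law}.$$

*Step 4: conclusion.* The limiting coordinates are almost surely positive, so we may take ratios. These ratios do not depend on $\varepsilon_n$ or on the normalization of $G$. By Lemma 5.3,
$$\Big(\frac{\mathbf X(u_i)-\mathbf X(p)}{\mathbf X(q)-\mathbf X(p)}\Big)_{i\le m}\longrightarrow\Big(\frac{X_{u_i}-X_p}{X_q-X_p}\Big)_{i\le m}\quad\text{in law}.$$
The two sides are the same function of $\varphi$, evaluated under $\mathbb P_{\gamma_n}$ and under $\mathcal M^\#_{\sigma^2}$ respectively.

Include $\lambda/3$ and $2\lambda/3$ among the $u_i$. By the normalization in $\mathcal H$, each $\varphi(u_i/\lambda)$ is then a continuous function of these ratios. Since $p$ and the $u_i$ are otherwise arbitrary, the finite-dimensional distributions of $\varphi$ converge. The functions are monotone and the limit is continuous, so the convergence holds in the uniform topology. ∎

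### 5.3 Proofs of Theorem 1.1 and Corollary 1.3

*Proof of Theorem 1.1.* The choice of $\ell$ means that $\theta^2M\ell=\lambda$. Write
$$A=\frac{M\ell}{2\mu}\,e^{\theta\xi}.$$
By the length and area laws recalled in Section 2.2, the law of $\xi$ under $e^{-\mu A+M\ell}\mathrm{QD}_{0,1}(\ell)$ is
$$C(\gamma,\mu)\,\lambda^{-1}\exp\Big(-\frac\lambda{\theta^2}\big(\cosh\theta\xi-1\big)-\pi\xi\Big)\,d\xi,$$
where $C(\gamma,\mu)$ does not depend on $\lambda$. The exponential converges to $e^{-\lambda\xi^2/2-\pi\xi}$ and is bounded by it.

Hence the total mass, divided by $C(\gamma,\mu)$, converges to $\sqrt{2\pi}\,\lambda^{-3/2}e^{\pi^2/(2\lambda)}$. By (1.1), this is $|\mathcal M_{\sigma^2}|$ times a numerical constant, which determines $C_\gamma$.

Under the normalized measure, $\xi$ is tight. Since $\mu=M^2\sin\theta$,
$$\frac{\pi\gamma^2\ell^2}{2A}=4\lambda\,\frac{\sin\theta}\theta\,e^{-\theta\xi}\longrightarrow\sigma^2\quad\text{in probability}.$$
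Thus (1.2) holds, and Theorem 1.2 gives the convergence of the normalized measures. ∎

*Proof of Corollary 1.3.* The variable $1/A$ has density proportional to $x^{\pi/\theta-1}e^{-x/(4\sin\theta)}$. For $x\ge1/(a\gamma^2)$, the logarithmic derivative of this density is at most $4a-1/(4\sin\theta)$, which is less than $-1$ for small $\gamma$. So under the conditioning, $1/A-1/(a\gamma^2)$ is stochastically dominated by a standard exponential variable. Therefore (1.2) holds with $\sigma^2=\pi/(2a)$. ∎
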